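\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Toric manifolds and positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every smooth projective toric variety admits a torus invariant Riemannian metric of positive Ricci curvature, and that so does the moment angle manifold of every simple polytope.
More generally, a compact complex manifold has a Riemannian metric of positive Ricci curvature if it underlies a Fano orbifold which is ramified along a simple normal crossing divisor.
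We also prove Stolz's conjecture on the Witten genus for all smooth projective toric varieties.
\end{abstract}

\maketitle

\section{Introduction}

A torus manifold is a closed orientable \(2n\)-manifold on which \(T^n\) acts effectively and with a fixed point.
The main examples are smooth projective toric varieties.
Wiemeler \cite{W} proved that a simply connected torus manifold with an invariant metric of non-negative sectional curvature is the quotient of a product of spheres by a free linear torus action.
In particular, the sum of its Betti numbers is at most \(2^n\).

In this paper we ask which of these restrictions remain if sectional curvature is replaced by Ricci curvature.
For projective toric varieties none of them does.

\begin{theorem}[Corollary \ref{cor:toric}]
\label{thm:A}
Every smooth projective toric variety admits a Riemannian metric of positive Ricci curvature which is invariant under the compact torus.
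\end{theorem}

By Delzant's theorem, this covers all closed symplectic toric manifolds.
Theorem \ref{thm:A} is a special case of the following result, in which no symmetry is assumed.

\begin{theorem}[Theorem \ref{thm:logfano}]
\label{thm:B}
Let \(X\) be a compact complex manifold and \(D_1+\dots+D_l\) a simple normal crossing divisor on \(X\).
Assume that there are positive integers \(m_1,\dots,m_l\) such that
\[
-K_X-\sum_i\Bigl(1-\frac1{m_i}\Bigr)D_i
\]
is ample.
Then the smooth manifold \(X\) admits a Riemannian metric of positive Ricci curvature.
\end{theorem}

If all \(m_i=1\), this is the well-known consequence of Yau's theorem \cite{Yau} for Fano manifolds.
If \(X\) is not Fano, the metric cannot be K\"ahler.
There are only finitely many toric Fano manifolds in each dimension, whereas Theorem \ref{thm:A} applies, for example, to every iterated blow-up of \(\C P^n\) along invariant subvarieties.

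The products of spheres in \cite{W} arise as moment angle manifolds.
For these we prove:

\begin{theorem}[Theorem \ref{thm:ma}]
\label{thm:C}
The moment angle manifold \(Z_P\) of every simple polytope \(P\) admits a torus invariant metric of positive Ricci curvature.
\end{theorem}

Moment angle manifolds are \(2\)-connected, and their homology can contain arbitrary torsion \cite{BoMe}.
It follows from Theorem \ref{thm:C} that \(M\times S^q\) admits positive Ricci curvature for every quasitoric manifold \(M\) and \(q\geq\max\{2,b_2(M)\}\) (Corollary \ref{cor:stable}).
We are not able to remove the factor \(S^q\) when \(M\) is quasitoric but not a projective toric variety.

Theorem \ref{thm:A} was known in real dimension four, by work of Bazaikin and Matvienko \cite{BM1}.
Corro and Galaz-Garc\'ia \cite{CG} treated torus actions of cohomogeneity two in all dimensions.
In higher dimensions, special toric varieties were covered by Yau's theorem, by the construction of metrics on fiber bundles \cite{Nash}, and, without invariance, by results on connected sums of projective spaces \cite{Per,Bur}.
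Bazaikin and Matvienko \cite{BM2} also constructed metrics of positive Ricci curvature on some moment angle manifolds, including a non-formal one.
To our knowledge, the general cases of Theorems \ref{thm:A} and \ref{thm:C} were open.

Stolz \cite{Stolz} conjectured that the Witten genus of a closed string manifold of positive Ricci curvature vanishes.
Wiemeler \cite{W2} confirmed this for toric Fano manifolds and for torus manifolds with invariant metrics of non-negative sectional curvature.
By Theorem \ref{thm:A}, the conjecture makes a prediction for all smooth projective toric varieties.
We show that this prediction is correct.

\begin{theorem}[Theorem \ref{thm:stolz}]
\label{thm:D}
Let \(X\) be a smooth projective toric variety of positive dimension whose first rational Pontrjagin class vanishes.
Then \(X\) is a toric \(\C P^1\)-bundle.
In particular, \(X\) bounds and its Witten genus is zero.
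\end{theorem}

The proof of Theorem \ref{thm:B} has two steps.
First, Yau's theorem for orbifolds gives a K\"ahler metric of positive Ricci curvature on \(X\) with cone angle \(2\pi/m_i\) along \(D_i\).
This step is standard, and conical metrics on toric varieties have been studied in \cite{BB,Leg}.
Then we leave the K\"ahler category and open the cone angles to \(2\pi\), one divisor at a time.

Rounding off a cone by a concave warping function is a classical device, see for example \cite{GY,SY}.
In our situation there is no product structure near the divisor, and the large positive curvature of the rounded cone does not help in directions tangent to the divisor.
We show that the error in these directions is small if the angle is opened slowly on a logarithmic scale.

The paper is organized as follows.
Section \ref{sec:pre} collects the facts which we need about orbifolds and torus bundles.
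In Section \ref{sec:cone} we show how to open a cone angle.
Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:toric}, Theorem \ref{thm:C} in Section \ref{sec:ma}, and Theorem \ref{thm:D} in Section \ref{sec:stolz}.

\section{Preliminaries}
\label{sec:pre}

All our orbifolds have the form \(Z/T\), where \(Z\) is a closed manifold and the torus \(T\) acts effectively and almost freely.
The orbifold charts are the slices of the action.

We use Yau's theorem \cite{Yau} in the following form; for orbifolds see \cite{BG,Faulk}.

\begin{theorem}
\label{thm:yau}
Let \(O\) be a compact K\"ahler orbifold and \(\rho\) a closed real \((1,1)\)-form representing \(2\pi c_1(O)\).
Then every K\"ahler class contains a unique K\"ahler form with Ricci form \(\rho\).
\end{theorem}

Suppose that \(c_1(O)\) is a K\"ahler class and that a compact group \(G\) acts holomorphically on \(O\).
By averaging, \(2\pi c_1(O)\) is represented by a \(G\)-invariant positive form \(\rho\).
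By uniqueness, the K\"ahler metric in the class \(c_1(O)\) with Ricci form \(\rho\) is \(G\)-invariant.
So \(O\) has a \(G\)-invariant metric of positive Ricci curvature.

Next we recall the Ricci curvature of an invariant metric on a principal bundle with fiber a torus \(K\).
Such a metric has the form
\[
g=h+\sum_{a,b}H_{ab}\,\theta_a\theta_b .
\]
Here \(h\) is a metric on the base, \((\theta_a)\) is a connection, and \(H\) is a function on the base with values in the inner products on the Lie algebra \(\mathfrak k\).
Put \(\Omega_a=d\theta_a\), \(v=\sqrt{\det H}\) and \(\Omega^X=\sum H_{ab}X^a\Omega_b\) for \(X\in\mathfrak k\).
For \(X,Y\in\mathfrak k\) and horizontal \(E\), O'Neill's formulas give
\begin{align}
\Ric(X,Y)&=-\tfrac12\bigl(Hv^{-1}\dv(vH^{-1}\nabla H)\bigr)(X,Y)+\tfrac14\langle\Omega^X,\Omega^Y\rangle,\label{eq:vv}\\
\Ric(X,E)&=\pm\tfrac12v^{-1}\dv(v\Omega^X)(E),\label{eq:vh}\\
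\Ric(E,E)&=\Ric_h(E,E)-\Hess(\log v)(E,E)\label{eq:hh}\\
&\qquad-\tfrac14\tr\bigl((H^{-1}E(H))^2\bigr)-\tfrac12\sum_{a,b}H_{ab}\langle i_E\Omega_a,i_E\Omega_b\rangle.\notag
\end{align}
All differential operators are those of \(h\), and \(\langle\alpha,\beta\rangle=\sum_{i,j}\alpha_{ij}\beta_{ij}\) for two-forms.
The sign in (\ref{eq:vh}) depends on conventions and plays no role.
Being local, the formulas also hold for almost free actions.
We write \(\Delta=\tr\Hess\).

\section{Opening cone angles}
\label{sec:cone}

Let \(O=Z/T\) be an orbifold, and let a compact group \(G\) act on \(Z\), commuting with \(T\).
Let \(C\subset T\) be a cyclic subgroup of order \(m\geq2\).
Assume that its fixed point set \(N\) has codimension two, that the normal bundle of \(N\) has a \(G\times T\)-invariant orientation, and that \(C\) acts freely on \(Z-N\).

An invariant tubular neighborhood of \(N\) with an invariant fiber metric provides polar coordinates \((r,\theta)\) on the normal discs.
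We make \(Z/C\) a smooth manifold by declaring \(re^{im\theta}\) to be a smooth coordinate on the quotient of each disc.
Any two invariant tubular neighborhoods are related by an equivariant diffeomorphism of \(Z\) and an orthogonal bundle isomorphism \cite[VI.2]{Bre}.
Hence, the smooth manifold \(Z/C\) is well defined up to equivariant diffeomorphism.
We put
\[
O'=(Z/C)/(T/C).
\]
This orbifold has the same underlying space as \(O\), but the group \(C\) has been removed from the local groups along \(D=N/T\).

\begin{theorem}
\label{thm:open}
If \(O\) admits a \(G\)-invariant metric of positive Ricci curvature, then so does \(O'\).
\end{theorem}

Let \(g\) be such a metric on \(O\).
It is the quotient of an invariant metric on \(Z\), and we use the tubular neighborhood given by the normal exponential map.
Then \(r\) is the distance to \(D\).
The rotations \(R_\theta\) of the normal discs define a circle action near \(D\) which commutes with \(G\).

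We compute in orbifold charts, with coordinates \((r,\theta,y)\), where \(y\) are coordinates on \(D\).
The constructions below do not depend on the charts and are \(G\)-invariant.
We first make the metric rotationally symmetric.
This is an instance of the interpolation by logarithmic cut-off functions which is developed in general in \cite{BH}.

\begin{lemma}
\label{lem:sym}
There is a \(G\)-invariant metric \(g_1\) of positive Ricci curvature on \(O\) which, near \(D\), is invariant under the rotations \(R_\theta\) and satisfies \(g_1(\partial_r,\cdot)=dr\).
\end{lemma}
\begin{proof}
In a chart, \(D\) is the fixed point set of \(C\), so it is totally geodesic.
Therefore \(g\) agrees up to \(O(r^2)\) with the connection metric of the normal bundle.
The latter is rotation invariant.
So all metrics \(R_\theta^*g\) have the same \(1\)-jet along \(D\).

Let \(\bar g\) be their average.
For a fixed \(1\)-jet, the Ricci tensor is an affine function of the second derivatives of the metric.
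Hence, along \(D\), the tensor \(\Ric(\bar g)\) is the average of the tensors \(R_\theta^*\Ric(g)\) and is positive definite.

Given \(\eta,r_0>0\), choose a function \(\chi(r)\in[0,1]\) which equals \(1\) near \(0\), vanishes for \(r\geq r_0\), and satisfies \(|r\chi'|+|r^2\chi''|\leq\eta\).
One can take \(\chi(r)=\chi_0(\delta\log(r/r_0))\) with a fixed cut-off function \(\chi_0\) and small \(\delta\).
Put \(g_1=g+\chi(\bar g-g)\).
The tensor \(\bar g-g\) is \(O(r^2)\), and its first derivatives are \(O(r)\).
It follows that
\[
\Ric(g_1)=(1-\chi)\Ric(g)+\chi\Ric(\bar g)+O(r+\eta)
\]
for \(r\leq r_0\), with constants independent of \(\eta\) and \(r_0\).
This is positive definite if \(\eta\) and \(r_0\) are small.
The last assertion holds for \(g\) by the Gauss lemma, hence also for \(\bar g\) and \(g_1\).
\end{proof}

\begin{lemma}
\label{lem:F}
For every \(\eta>0\) there is a smooth concave function \(F_1\) on \([0,\infty)\) such that \(F_1(r)=mr\) near \(0\), \(F_1(r)=r+c\) for large \(r\) and some constant \(c\), and
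\[
1\leq F_1'\leq m,\qquad 0\leq1-\frac{rF_1'}{F_1}\leq\eta .
\]
\end{lemma}
\begin{proof}
Choose a smooth non-increasing function \(p\colon\R\to[1,m]\) with \(p=m\) near \(-\infty\), \(p=1\) near \(+\infty\) and \(|p'|\leq\eta\).
Let \(F_1(r)=\int_0^rp(\log\rho)\,d\rho\).
Then
\[
\frac{F_1(r)}r=\int_{-\infty}^0p(\log r+\sigma)e^\sigma\,d\sigma .
\]
Hence, \(F_1'\leq F_1/r\leq F_1'+\eta\).
Since \(F_1/r\geq1\), the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
By Lemma \ref{lem:sym}, we may assume that for \(r\leq r_1\)
\[
g=h+r^2e^{2w}\vartheta^2,\qquad h=dr^2+\sum h_{ij}\,dy_idy_j,\qquad\vartheta=d\theta+\sum a_i\,dy_i .
\]
A smooth rotation invariant function is a smooth function of \((r^2,y)\).
Moreover, the functions \(g(\partial_\theta,\partial_{y_i})\) vanish at \(r=0\), and \(g(\partial_\theta,\partial_\theta)=r^2+O(r^4)\).
Therefore \(w\), \(a_i\) and \(h_{ij}\) are smooth functions of \((r^2,y)\), and \(w=0\) at \(r=0\).

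This has the following consequences, where Hessians and divergences are taken with respect to \(h\).
\begin{itemize}
\item \(dw=O(r)\) and \(\Hess r=O(r)\). Hence the tensor
\[
B=\tfrac1r\bigl(\Hess r+dr\otimes dw+dw\otimes dr\bigr)
\]
is bounded.
\item The form \(\Omega=d\vartheta\) and its divergence are bounded, and \(\Omega(\partial_r,\cdot)=O(r)\).
\end{itemize}

For a function \(F(r)\) consider the metric
\[
g_F=h+\varphi^2\vartheta^2,\qquad\varphi=Fe^w .
\]
The choice \(F(r)=r\) gives back \(g\).
Let \(U\) be the unit vector in the direction of \(\partial_\theta\), and let \(E\) be horizontal.
For circle bundles, (\ref{eq:vv})--(\ref{eq:hh}) read
\begin{align*}
\Ric(U,U)&=-\frac{\Delta\varphi}\varphi+\frac{\varphi^2}4|\Omega|^2,\\
\Ric(U,E)&=\pm\frac12\bigl(\varphi\,(\dv\Omega)(E)+3\,\Omega(\nabla\varphi,E)\bigr),\\
\Ric(E,E)&=\Ric_h(E,E)-\frac{\Hess\varphi(E,E)}\varphi-\frac{\varphi^2}2|i_E\Omega|^2 .
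\end{align*}

Assume that \(F(0)=0\) and \(1\leq F'\leq m\).
Then \(\varphi=O(r)\) and \(\nabla\varphi=e^wF'\partial_r+O(r^2)\).
So all terms which contain \(\Omega\) are \(O(r)\).
Furthermore,
\[
\frac{\Hess\varphi}\varphi=\frac{F''}F\,dr^2+\frac{rF'}F\,B+\Hess w+dw^2 .
\]
We compare \(g_F\) with \(g\) by the isometry of tangent spaces which is the identity on the horizontal space and matches the unit vectors \(U\).
If \(u\) denotes the one-form dual to \(U\), we obtain
\begin{equation}
\label{eq:main}
\Ric(g_F)=\Ric(g)-\frac{F''}F\,(dr^2+u^2)+\Bigl(1-\frac{rF'}F\Bigr)\bigl(B+(\tr B)\,u^2\bigr)+O(r).
\end{equation}
The constant in the last term depends only on \(g\) and \(m\).

Let \(\Ric(g)\geq\kappa>0\).
Choose \(\eta>0\) and \(0<r_2\leq r_1\) so small that the last two terms of (\ref{eq:main}) have total norm at most \(\kappa/2\) whenever \(r\leq r_2\) and \(|1-rF'/F|\leq\eta\).
Take \(F_1\) from Lemma \ref{lem:F} and put \(F_s(r)=sF_1(r/s)\) for \(s>0\).
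This function is concave and satisfies the same inequalities as \(F_1\).
Hence,
\begin{equation}
\label{eq:pos}
\Ric(g_{F_s})\geq\kappa/2\qquad\text{for }0<r\leq r_2\text{ and all }s>0.
\end{equation}

For small \(s\) we have \(F_s(r)=r+sc\) on \([r_2/2,r_2]\).
Fix a smooth function \(\psi\) which vanishes on \([0,r_2/2]\) and equals \(1\) near \(r_2\), and put
\[
F=F_s-sc\,\psi .
\]
Then \(g_F=g\) near \(r=r_2\), so we can extend \(g_F\) by \(g\) to \(O-D\).
On \(\{r_2/2\leq r\leq r_2\}\) the metric \(g_F\) converges smoothly to \(g\) as \(s\to0\).
Together with (\ref{eq:pos}), this shows that \(\Ric(g_F)\geq\kappa/2\) on \(O-D\) for small \(s\).

Near \(D\) we have \(F=mr\).
With \(\theta'=m\theta\) the metric becomes
\[
g_F=dr^2+\sum h_{ij}\,dy_idy_j+r^2e^{2w}\Bigl(d\theta'+m\sum a_i\,dy_i\Bigr)^2 .
\]
The tensors \(dr^2+r^2d\theta'^2\) and \(r^2d\theta'\) are smooth in the coordinate \(re^{i\theta'}\), and \((e^{2w}-1)/r^2\) is a smooth function of \((r^2,y)\).
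Therefore \(g_F\) is a smooth metric on \(O'\).
By continuity, its Ricci curvature is at least \(\kappa/2\) everywhere.
\end{proof}

\section{Projective toric manifolds}
\label{sec:toric}

In this section we prove the equivariant form of Theorem \ref{thm:B}.
The components \(D_i\) of a simple normal crossing divisor are smooth by definition.

\begin{theorem}
\label{thm:logfano}
Let \(X\), \(D_i\) and \(m_i\) be as in Theorem \ref{thm:B}.
Let \(G\) be a compact group which acts holomorphically on \(X\) and preserves each \(D_i\).
Then \(X\) admits a \(G\)-invariant Riemannian metric of positive Ricci curvature.
\end{theorem}
\begin{proof}
Let \(s_i\) be the canonical section of \(L_i=\mathcal O(D_i)\).
The \(G\)-action lifts to \(L_i\) and preserves \(s_i\).
Choose invariant Hermitian metrics on the \(L_i\).
Let \(Z\to X\) be the principal \(T^l\)-bundle of tuples \(p=(e_1,\dots,e_l)\) of unit vectors \(e_i\in L_i\).
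Define \(\sigma_i\colon Z\to\C\) by \(s_i=\sigma_i(p)e_i\).

For a tuple \(\mathbf m=(m_1,\dots,m_l)\) of positive integers let
\[
Z_{\mathbf m}=\{(p,\zeta)\in Z\times\C^l;\ \sigma_i(p)=\zeta_i^{m_i}\text{ for all }i\}.
\]
This is a closed manifold, because the \(D_i\) cross normally.
The torus \(T^l\) acts on it effectively and almost freely by
\[
t\cdot(p,\zeta)=\bigl((t_1^{m_1},\dots,t_l^{m_l})\,p,\ t^{-1}\zeta\bigr).
\]
The quotient \(X_{\mathbf m}=Z_{\mathbf m}/T^l\) is the usual complex orbifold which is ramified of order \(m_i\) along \(D_i\).
Its holomorphic charts are obtained by taking \(m_i\)-th roots of local equations of the \(D_i\).
Its canonical class is \(K_X+\sum(1-1/m_i)D_i\), and \(X_{(1,\dots,1)}=X\).

For the given tuple \(\mathbf m\), the class \(c_1(X_{\mathbf m})\) is represented by a K\"ahler form \(\omega\) on \(X\).
For small \(\varepsilon>0\),
\[
\omega+\varepsilon\sqrt{-1}\,\partial\bar\partial\sum_i|s_i|^{2/m_i}
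\]
is a K\"ahler form on the orbifold \(X_{\mathbf m}\) in the same class.
By Theorem \ref{thm:yau} and the remark following it, \(X_{\mathbf m}\) has a \(G\)-invariant metric of positive Ricci curvature.

It remains to show that this property passes from \(X_{\mathbf m}\) to \(X_{\mathbf m'}\), where \(\mathbf m'\) is obtained from \(\mathbf m\) by replacing an entry \(m_j\geq2\) by \(1\).
Let \(C\) be the subgroup of order \(m_j\) of the \(j\)-th factor of \(T^l\).
It fixes \(N=\{\zeta_j=0\}\subset Z_{\mathbf m}\) and acts freely on the complement.
The map \(\zeta_j\mapsto\zeta_j^{m_j}\) induces an equivariant homeomorphism
\[
Z_{\mathbf m}/C\to Z_{\mathbf m'},
\]
which is a diffeomorphism outside \(N\).

On \(Z_{\mathbf m'}\) the \(j\)-th coordinate is an equivariant function with regular value \(0\).
Together with an equivariant retraction onto \(N\), it identifies a neighborhood of \(N\) in \(Z_{\mathbf m'}\) with \(N\times D^2\).
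This identification lifts to an invariant tubular neighborhood \(N\times D^2\) in \(Z_{\mathbf m}\) with fiber coordinate \(\zeta_j=re^{i\theta}\).
We use it to define the smooth structure on \(Z_{\mathbf m}/C\), as in Section \ref{sec:cone}.

The smooth normal coordinate is then \(re^{im_j\theta}\) on \(Z_{\mathbf m}/C\), and \(r^{m_j}e^{im_j\theta}\) on \(Z_{\mathbf m'}\).
Replace \(r^{m_j}\), for small \(r\), by a function with positive derivative which is linear near \(0\).
This changes the above homeomorphism into an equivariant diffeomorphism.
Hence, \((X_{\mathbf m})'\) is \(G\)-equivariantly diffeomorphic to \(X_{\mathbf m'}\), and Theorem \ref{thm:open} applies.
After at most \(l\) steps we arrive at \(X\).
\end{proof}

\begin{cor}
\label{cor:nef}
Let \(X\) be a projective manifold and \(D=\sum D_i\) a simple normal crossing divisor.
Assume that \(-(K_X+D)\) is nef and that \(\sum a_iD_i\) is ample for some positive integers \(a_i\).
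Then \(X\) admits a metric of positive Ricci curvature.
It can be chosen invariant under any compact group of automorphisms which preserves each \(D_i\).
\end{cor}
\begin{proof}
Let \(a\) be a common multiple of the \(a_i\), and put \(m_i=a/a_i\).
Then
\[
-K_X-\sum_i\Bigl(1-\frac1{m_i}\Bigr)D_i=-(K_X+D)+\frac1a\sum_ia_iD_i
\]
is the sum of a nef and an ample class, hence ample.
\end{proof}

\begin{cor}
\label{cor:toric}
Every smooth projective toric variety admits a metric of positive Ricci curvature which is invariant under the compact torus.
\end{cor}
\begin{proof}
The invariant prime divisors \(D_i\) cross normally, and \(K_X+\sum D_i\) is trivial \cite{CLS}.
Take the lattice polytope of an ample line bundle.
After a dilation and a translation, it contains the origin in its interior.
The corresponding ample divisor \(\sum a_iD_i\) then has all \(a_i>0\).
Now apply Corollary \ref{cor:nef}.
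\end{proof}

Theorem \ref{thm:logfano} also gives examples which are not toric.

\begin{example}
Let \(n\geq3\), and let \(Y\) be a smooth hypersurface of degree \(d\) in a hyperplane of \(\C P^n\).
Let \(X\) be the blow-up of \(\C P^n\) along \(Y\), with hyperplane class \(H\) and exceptional divisor \(E\).
The strict transform \(D_1\) of the hyperplane has class \(H-E\), and
\[
-K_X-\Bigl(1-\frac1m\Bigr)D_1=\frac1m\bigl((nm+1)H-E\bigr).
\]
The classes \(H\) and \(dH-E\) are nef, and \(X\) has Picard number two.
So this class is ample for \(nm+1>d\).
Hence, \(X\) admits positive Ricci curvature for every \(d\).
For \(d>n+1\), the class \(-K_X\) is negative on the lines in \(D_1\).
So in this case \(X\) does not even have a K\"ahler metric of non-negative Ricci curvature.
\end{example}

\section{Moment angle manifolds and quasitoric manifolds}
\label{sec:ma}

Let \(P=\{x\in\R^n;\ \ell_i(x)\geq0,\ i=1,\dots,m\}\) be a simple polytope with \(m\) facets, where the \(\ell_i\) are affine functions.
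Its moment angle manifold is
\[
Z_P=\bigl\{z\in\C^m;\ \text{there is an }x\in P\text{ with }|z_i|^2=\ell_i(x)\text{ for all }i\bigr\}.
\]
It is a closed \(2\)-connected manifold with an action of \(T^m\) \cite{BP}.
Its equivariant diffeomorphism type does not change if the \(\ell_i\) are multiplied by positive constants or are slightly perturbed.

For principal bundles over manifolds, the next lemma is due to Gilkey, Park and Tuschmann \cite{GPT}.
We include a proof because our base is an orbifold.

\begin{lemma}
\label{lem:gpt}
Let a torus \(T\) act effectively on a closed manifold \(Z\) with \(H^1(Z;\R)=0\), and let \(K\subset T\) be a subtorus which acts almost freely.
If \(Z/K\) has an invariant metric \(h\) of positive Ricci curvature, then \(Z\) has a \(T\)-invariant metric of positive Ricci curvature.
\end{lemma}
\begin{proof}
By Hodge theory and averaging, there is a \(T\)-invariant connection \((\theta_a)\) whose curvature forms \(\Omega_a\) are harmonic.
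These forms are linearly independent.
Otherwise a non-trivial linear combination of the \(\theta_a\) would be a closed one-form with a non-zero period on a \(K\)-orbit.
Hence, the matrix \(A_{ab}\) of mean values of the functions \(\langle\Omega_a,\Omega_b\rangle\) is positive definite.

Let \(S_{ab}\) be the function of mean value zero with
\[
\Delta S_{ab}=\tfrac12\bigl(\langle\Omega_a,\Omega_b\rangle-A_{ab}\bigr).
\]
It is invariant under \(T\).
Consider the metric on \(Z\) given by \(h\), \((\theta_a)\) and \(H=t^2(I+t^2S)\).
We evaluate (\ref{eq:vv})--(\ref{eq:hh}) on horizontal unit vectors and on \(t^{-1}\) times a fixed basis of \(\mathfrak k\).
Since \(\dv\Omega_a=0\), the Ricci tensor has the block form
\[
\begin{pmatrix}
\Ric_h+O(t^2)&O(t^3)\\
O(t^3)&\frac{t^2}4A+O(t^4)
\end{pmatrix}.
\]
This is positive definite for small \(t>0\).
\end{proof}

\begin{theorem}
\label{thm:ma}
For every simple polytope \(P\), the manifold \(Z_P\) admits a \(T^m\)-invariant metric of positive Ricci curvature.
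\end{theorem}
\begin{proof}
We may assume that the origin is an interior point of \(P\).
After rescaling and perturbing the \(\ell_i\), we have \(\ell_i(x)=\langle\mu_i,x\rangle+1\) with \(\mu_i\in\Q^n\).
Let \(\Lambda\) be the lattice generated by the \(\mu_i\), and let \(K\) be the kernel of the homomorphism \(T^m\to\R^n/\Lambda\) induced by \(e_i\mapsto\mu_i\).
Since \(\Z^m\to\Lambda\) is onto, \(K\) is a torus.

The manifold \(Z_P\) is a regular level set of the moment map of the \(K\)-action on \(\C^m\).
So \(O=Z_P/K\) is a K\"ahler orbifold \cite{LT}.
Let \(L_i\) be the line bundle on \(O\) associated to the \(i\)-th coordinate of \(\C^m\).
The reduced K\"ahler class is a positive multiple of
\[
\sum_i\ell_i(0)\,c_1(L_i)=\sum_ic_1(L_i).
\]
The tangent bundle of \(O\) is stably isomorphic to \(\bigoplus L_i\).
Therefore \(c_1(O)\) is a K\"ahler class.
By Theorem \ref{thm:yau}, \(O\) has an invariant metric of positive Ricci curvature.
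Now apply Lemma \ref{lem:gpt}.
\end{proof}

A quasitoric manifold \(M\) over \(P\), with its standard smooth structure, is the quotient of \(Z_P\) by a freely acting subtorus of dimension \(m-n=b_2(M)\) \cite{BP}.
Positive Ricci curvature need not descend to such a quotient.
However, it does so in the sense of Bakry and \'Emery, as observed by Lott \cite{Lott}.
This gives the following stable result.

\begin{cor}
\label{cor:stable}
Let \(M\) be a quasitoric manifold, and let \(Y\) be a closed manifold of positive Ricci curvature with \(\dim Y\geq b_2(M)\).
Then \(M\times Y\) admits a metric of positive Ricci curvature which is invariant under the torus acting on \(M\).
\end{cor}
\begin{proof}
Let \(b=b_2(M)\) and \(q=\dim Y\).
Write the metric of Theorem \ref{thm:ma} as in Section \ref{sec:pre}, with respect to the bundle \(Z_P\to M\), and put \(\phi=\log v\).
By the Cauchy--Schwarz inequality,
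\[
\tfrac14\tr\bigl((H^{-1}E(H))^2\bigr)\geq\tfrac1b\,d\phi(E)^2 .
\]
So (\ref{eq:hh}) implies that \(\Ric_h-\Hess\phi-\frac1b\,d\phi^2>0\).

Consider the warped product \(h+\varepsilon^2e^{2\phi/q}g_Y\).
Its Ricci tensor has no mixed terms.
On \(TM\) it equals \(\Ric_h-\Hess\phi-\frac1q\,d\phi^2\), which is positive because \(q\geq b\).
On unit vectors tangent to \(Y\) it is at least \(c\,\varepsilon^{-2}-c'\), with constants \(c,c'>0\).
This is positive for small \(\varepsilon\).
\end{proof}

\section{Applications to Stolz's conjecture}
\label{sec:stolz}

Let \(X\) be a smooth projective toric variety of dimension \(n\geq1\), and let \(\mu_1,\dots,\mu_m\) be the primitive generators of the rays of its fan.
We call two distinct indices \emph{adjacent} if their rays span a cone of the fan.
A \emph{primitive collection} is a minimal set \(S\) of indices whose rays do not span a cone.
Its \emph{primitive relation} is
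\[
\sum_{i\in S}\mu_i=\sum_{l\in\sigma}a_l\mu_l,\qquad a_l>0,
\]
where \(\sigma\) indexes the rays of the smallest cone which contains the left-hand side.
We use two results of Batyrev \cite[Propositions 3.1 and 3.2]{Bat}.
First, \(S\cap\sigma=\emptyset\).
Second, since \(X\) is projective, there is a primitive collection with \(\sum_{i\in S}\mu_i=0\).

Projectivity also provides a convex function \(\gamma\colon\R^n\to\R\) which is linear on each cone and satisfies
\[
\gamma(x+x')\leq\gamma(x)+\gamma(x'),
\]
with equality if and only if \(x\) and \(x'\) lie in a common cone \cite{CLS}.

\begin{theorem}
\label{thm:stolz}
If \(p_1(X)=0\) in \(H^4(X;\Q)\), then \(X\) is a toric \(\C P^1\)-bundle.
In particular, \(X\) is an oriented boundary and its Witten genus vanishes.
\end{theorem}
\begin{proof}
Let \(R=\{k\in\Q^m;\ \sum k_i\mu_i=0\}\).
By the Danilov--Jurkiewicz theorem, \(H^4(X;\Q)\) is the space of quadratic forms on \(R\), modulo the forms \(k_ik_j\) with \(i\neq j\) not adjacent.
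The class \(p_1(X)\) is represented by \(\sum k_i^2\) \cite{BP}.
So there are numbers \(c_{ij}=c_{ji}\), with \(c_{ij}=0\) if \(i=j\) or if \(i\) and \(j\) are adjacent, such that
\begin{equation}
\label{eq:string}
\sum_ik_i^2+\sum_{i<j}c_{ij}k_ik_j=0\qquad\text{for all }k\in R.
\end{equation}

\textbf{Claim:} \(c_{ij}\leq-2\) whenever \(i\neq j\) are not adjacent.

We use induction on \(\delta(i,j)=\gamma(\mu_i)+\gamma(\mu_j)-\gamma(\mu_i+\mu_j)\), which takes finitely many values.
Let \(x=\mu_i+\mu_j=\sum_{l\in\sigma}a_l\mu_l\) be the primitive relation of \(\{i,j\}\).
Inserting it into (\ref{eq:string}) gives
\begin{equation}
\label{eq:rec}
c_{ij}=-2-\sum_{l\in\sigma}a_l^2+\sum_{l\in\sigma}a_l(c_{il}+c_{jl}).
\end{equation}
Let \(l\in\sigma\).
The smallest cone which contains \(x+\mu_l\) is the one indexed by \(\sigma\), and \(j\notin\sigma\).
Since \(x+\mu_l=\mu_j+(\mu_i+\mu_l)\), the vectors \(\mu_j\) and \(\mu_i+\mu_l\) do not lie in a common cone.
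Hence,
\[
\gamma(x)+\gamma(\mu_l)=\gamma(x+\mu_l)<\gamma(\mu_j)+\gamma(\mu_i+\mu_l).
\]
This means that \(\delta(i,l)<\delta(i,j)\).
So \(c_{il}\leq0\), either by the induction hypothesis or because \(i\) and \(l\) are adjacent.
In the same way \(c_{jl}\leq0\).
Now the claim follows from (\ref{eq:rec}).

Next let \(S\) be a primitive collection with at least three elements.
Its elements are pairwise adjacent.
So its primitive relation and (\ref{eq:string}) give
\[
|S|+\sum_{l\in\sigma}a_l^2-\sum_{i\in S}\sum_{l\in\sigma}a_lc_{il}=0 .
\]
This contradicts the claim.
Therefore every primitive collection has two elements.

In particular, we may assume that \(\mu_1+\mu_2=0\).
By (\ref{eq:rec}), \(c_{12}=-2\).
The symmetric bilinear form associated to (\ref{eq:string}) vanishes on \(R\).
Evaluating it on \((1,1,0,\dots,0)\) and \(k\in R\), we get
\[
\sum_{j\geq3}(c_{1j}+c_{2j})k_j=0 .
\]
Since the fan is complete, there is a \(k\in R\) all of whose entries are positive.
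By the claim, the indices \(1\) and \(2\) are therefore adjacent to every \(j\geq3\).

Thus \(\{1,2\}\) is disjoint from all other primitive collections.
So the cones of the fan are \(\tau\), \(\tau+\R_{\geq0}\mu_1\) and \(\tau+\R_{\geq0}\mu_2\), where \(\tau\) runs through the cones which contain neither \(\mu_1\) nor \(\mu_2\).
The projection along \(\mu_1\) maps these cones \(\tau\) onto a smooth complete fan.
Hence, \(X\) is a \(\C P^1\)-bundle with structure group \(\C^*\) over a smooth complete toric variety \cite[Theorem 3.3.19]{CLS}.

The structure group reduces to \(S^1\), so \(X\) is the boundary of an oriented \(D^3\)-bundle.
Therefore all Pontrjagin numbers of \(X\) vanish, and so does its Witten genus.
\end{proof}

The first rational Pontrjagin class of a string manifold is zero.
Hence, Stolz's conjecture holds for all smooth projective toric varieties.

\end{document}
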